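# One scalar control suffices: small-time controllability of the bilinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every closed connected Riemannian manifold, the Schrödinger equation with a single scalar control can approximate every unitary operator in arbitrarily small time. This holds for every bounded drift potential and for an explicit open dense set of control potentials. We also solve the minimal-time problem for the particle in a box and for the planar rotor. Finally, we disprove the conjecture of Beschastnyi, Boscain and Sigalotti that quantum small-time controllability implies classical small-time controllability.

## 1. Introduction

Consider on $\mathcal H=L^2(M)$ the equation
$$i\partial_t\psi=(H_0+u(t)W)\psi,\qquad H_0=-\tfrac12\Delta+V, \tag{1}$$
with real potentials $V,W$. A *propagator of duration $T$* is the evolution operator of a piecewise constant control $u:[0,T]\to\mathbb R$. Give the unitary group $\mathcal U(\mathcal H)$ the strong topology. Let $\mathcal R_T$ be the closure in $\mathcal U(\mathcal H)$ of the propagators of duration at most $T$, and put
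$$G=\bigcap_{T>0}\mathcal R_T .$$

As in [BBS], $T_q=0$ means that any unit vector can be steered arbitrarily close to any other in arbitrarily small time. Similarly, $T_c=0$ means that this holds in $T^*M$, from a dense set of initial points, for the Hamiltonian $\frac12|p|^2+V+uW$. The equality $G=\mathcal U(\mathcal H)$ implies $T_q=0$. It also gives simultaneous control of any finite orthonormal family.

### Previous results

In large time, (1) is generically approximately controllable [CMSB, MS]. In small time there are obstructions: for uniform fields on $\mathbb R^d$ with subquadratic $V$ [BCT], and for $W$ constant on an open set [BBS]. It is conjectured in [BBS] that $T_c>0$ implies $T_q>0$.

The first small-time controllable Schrödinger equations were found by Beauchard and Pozzoli. They use two controls on $\mathbb R^d$, one of which multiplies $|x|^2$ [BP1], or $2d$ controls on $\mathbb T^d$, or $d+1$ controls on $\mathbb R^d$ [BP2]. Parada [P] treats compact normal homogeneous spaces, with $d+2$ potentials on $S^d$. He also reports a joint result on all closed manifolds, which uses a large family of potentials built from a Nash embedding. On tori, Nersesyan [N] treats stronger norms and nonlinear equations, with at least three potentials.

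To my knowledge, no equation of the form (1) was known to satisfy $T_q=0$. With one control, the known example replaces $-\Delta$ on the circle by $|\Delta|^\alpha$, $\alpha>5/2$, with $W=\cos x$ [BCC]. The physical case $\alpha=1$ is recorded as open in [BBS]. The minimal time for this rotor and for the particle in a box is listed as unknown in [BCS].

### New results

Let $W$ be a smooth Morse function on a closed manifold of dimension $d\ge1$, with local minima $o_1,\dots,o_k$. In suitable normal coordinates at $o_a$,
$$W=W(o_a)+Q_a(x)+C_a(x)+O(|x|^4),\qquad Q_a=\tfrac12\sum_j\kappa_{a,j}x_j^2,$$
where $C_a$ is a cubic form. We use two conditions.

* **(H1)** The $kd$ numbers $\kappa_{a,j}$ are pairwise distinct.
* **(H2)** For each $a$, no nontrivial change of signs of the variables preserves $C_a$. Moreover, the variables cannot be split into two nonempty groups so that each monomial of $C_a$ involves only one group.

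Condition (H2) depends only on the set of monomials present, and it persists when this set grows. Hence the Morse functions satisfying (H1) and (H2) form a $C^3$-open set. This set is $C^\infty$-dense, as one sees by perturbing the 3-jets at the minima. In dimension one, (H2) says $W'''(o_a)\neq0$. An example on the circle is $W=\cos x+\frac14\sin 2x$.

**Theorem A.** *Let $M$ be a closed connected Riemannian manifold and $W$ a Morse function satisfying (H1) and (H2). Then $G=\mathcal U(L^2(M))$ for every $V\in L^\infty(M)$. In particular $T_q=0$.*

**Theorem B (planar rotor).** *Let $M=\mathbb R/2\pi\mathbb Z$, $W=\cos x$ and $V\in L^\infty$. Then $G$ is the group of all unitaries commuting with the reflection $x\mapsto-x$. In particular, for $V=0$, we have $T_q=0$ on odd functions and on even functions.*

**Theorem C (particle in a box).** *Let $M=(0,1)$ with Dirichlet conditions, $W=x$ and $V\in L^\infty$. Then $G=\mathcal U(L^2(0,1))$.*

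**Theorem D (the conjecture of [BBS] is false).** *On Euclidean $\mathbb R^2$, let $W(x,y)=y$. There is a smooth $V\ge0$ such that every $H_0+uW$ is essentially self-adjoint on $C_c^\infty$, $T_q=0$, and $T_c=+\infty$.*

These results concern approximation in $L^2$ and give no bound on the size of the controls. Theorem D does not decide the conjecture restricted to compact manifolds.

### Method

The saturation method of Duca and Nersesyan [DN] yields $e^{-it|\nabla W|^2}$ only for $t\ge0$, and with one control it stops there. We instead collapse the wave function onto the minima of $W$. We reach arbitrarily small scales in a fixed short time, while the rescaled wave function stays close to a compact set. At small scales, any unitary can be applied quickly to the rescaled profile. A time-reversed collapse then leads to the target.

Several ideas are borrowed. Trading small scales for short times comes from [BP1], and transport by large phases from [BP2, BCP]. The formal universality of quadratic and cubic Hamiltonians is due to Lloyd and Braunstein [LB]. Amplification by squeezing appears in [A+].

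## 2. Preliminaries

Write $D_j=-i\partial_j$. We use three standard facts about self-adjoint operators; for the first two see [RS, Ch. VIII].

* **(F1)** If $A_n\to A$ pointwise on a core of $A$, then $f(A_n)\to f(A)$ strongly for every bounded continuous $f$.
* **(F2)** If $A+B$ is essentially self-adjoint on $D(A)\cap D(B)$, then $(e^{iA/n}e^{iB/n})^n\to e^{i(A+B)}$ strongly.
* **(F3)** If $A$ has an orthonormal eigenbasis, then $e^{it_nA}\to1$ strongly for some $t_n\to+\infty$. Hence a closed semigroup containing $e^{itA}$ for $t\ge0$ contains it for all $t\in\mathbb R$.

The set $G$ is a closed semigroup. It contains $e^{icW}=\lim_{\tau\downarrow0}e^{-i(\tau H_0-cW)}$ for all real $c$. A bounded change of $V$ changes a propagator of duration $T$ by $O(T)$ in norm, uniformly in $u$. So **$G$ is unchanged by bounded changes of $V$**.

Define $U^\top\psi=\overline{U^{-1}\bar\psi}$. If $U$ is a propagator, then $U^\top$ is the propagator of the time-reversed control. Hence $G^\top=G$.

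**Lemma 1.** *Let $\Sigma\subset\mathcal U(L^2(\mathbb R^d))$ be a closed semigroup containing $e^{itD_j^2}$, $e^{ity_j^2}$ and $e^{it\cos(\xi\cdot y)}$ for all $j$, $t\in\mathbb R$ and $\xi\in\mathbb R^d$. Then $\Sigma$ contains every unitary commuting with the parity operator $\Pi\phi(y)=\phi(-y)$. If $\Sigma$ also contains every $e^{it\sin(\xi\cdot y)}$, it is the whole unitary group.*

*Proof.* Let $\mathfrak g$ be the set of bounded self-adjoint $A$ with $e^{itA}\in\Sigma$ for all real $t$. It is a real vector space by (F2), and it is closed under bounded strong limits.

It is invariant under conjugation by $e^{itD_j^2}$ and $e^{ity_j^2}$. These conjugations generate the action of $SL_2(\mathbb R)$ on $\operatorname{span}(y_j,D_j)$, which is transitive on nonzero vectors. So $\mathfrak g$ contains every $\cos(\xi\cdot y+\zeta\cdot D)$. In the second case it also contains every $\sin(\xi\cdot y+\zeta\cdot D)$.

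The Weyl operators $e^{i(\xi\cdot y+\zeta\cdot D)}$ span an irreducible unital $*$-algebra. By the bicommutant and Kaplansky theorems, every bounded self-adjoint operator is a bounded strong limit of real combinations of these sines and cosines. The map $A\mapsto\frac12(A+\Pi A\Pi)$ fixes the cosines and kills the sines. Thus $\mathfrak g$ contains all bounded self-adjoint operators commuting with $\Pi$, and in the second case all bounded self-adjoint operators. Exponentiating gives the result. ∎

## 3. Collapse, act, reverse

Suppose $\mathcal H=\bigoplus_{a=1}^k\mathcal H_a$ orthogonally. Let $\mathcal E_a$ be closed subspaces of $L^2$ spaces. All these spaces are assumed infinite-dimensional and invariant under complex conjugation. Let $J^a_\delta:\mathcal E_a\to\mathcal H$ be linear contractions commuting with conjugation, such that $\|J^a_\delta\phi\|\to\|\phi\|$ as $\delta\to0$.

We say that **collapse holds** if the following is true. For every $\varepsilon>0$ and all finite families $\psi_{a,i}\in\mathcal H_a$, there are profiles $\phi_{a,i}\in\mathcal E_a$, scales $\delta_n\to0$, and propagators $U_n$ of duration at most $\varepsilon$, such that
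$$\|U_n\psi_{a,i}-J^a_{\delta_n}\phi_{a,i}\|\le\varepsilon\qquad\text{for all }n,a,i .$$
The profiles may depend on $\varepsilon$, but not on $n$.

Let $\mathcal K$ be the set of $(Z_a)\in\prod_a\mathcal U(\mathcal E_a)$ with the following property. Given $\varepsilon>0$ and finite families $\phi_{a,i}\in\mathcal E_a$, for every sufficiently small $\delta$ there are a propagator $U$ of duration at most $\varepsilon$ and scalars $|z_a|=1$ with
$$\|UJ^a_\delta\phi_{a,i}-z_aJ^a_\delta Z_a\phi_{a,i}\|\le\varepsilon\qquad\text{for all }a,i .$$
Then $\mathcal K$ is a closed semigroup containing the torus $\mathbb T^k$ of tuples of unimodular scalars. In both definitions it suffices to test dense sets of vectors.

**Proposition 2.** *If collapse holds and $\mathcal K=\prod_a\mathcal U(\mathcal E_a)$, then $G\supset\prod_a\mathcal U(\mathcal H_a)$.*

*Proof.* Fix $Y\in\prod_a\mathcal U(\mathcal H_a)$, orthonormal bases $(\psi_{a,i})_i$ of $\mathcal H_a$, and an integer $N$. Apply collapse simultaneously to $\psi_{a,i}$ and $\overline{Y\psi_{a,i}}$ for $i\le N$. Call the profiles $\phi_{a,i}$ and $\overline{\phi'_{a,i}}$. Then
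$$\|U_n\psi_{a,i}-J^a_{\delta_n}\phi_{a,i}\|\le\varepsilon,\qquad \|U_n^\top J^a_{\delta_n}\phi'_{a,i}-Y\psi_{a,i}\|\le\varepsilon .$$
Letting $n\to\infty$ shows that $(\phi_{a,i})_i$ and $(\phi'_{a,i})_i$ have Gram matrices $I+O(\varepsilon)$. By Gram–Schmidt, there are unitaries $Z_a$ with $Z_a\phi_{a,i}=\phi'_{a,i}+O_N(\varepsilon)$.

Since $(Z_a)\in\mathcal K$, for large $n$ there is a propagator $U$ of duration at most $\varepsilon$ with
$$U_n^\top UU_n\psi_{a,i}=z_aY\psi_{a,i}+O_N(\varepsilon).$$
Let $\varepsilon\to0$ and then $N\to\infty$. By compactness, $\widetilde Y:=z(Y)Y\in G$ for some $z(Y)\in\mathbb T^k$.

It remains to remove the phases. The closed subsemigroup $G\cap\mathbb T^k$ of a compact group is a group. It contains $\widetilde Y\,\widetilde{Y^{-1}}$, so $\widetilde Y^{-1}\in G$. Since $\mathbb T^k$ is central in $\prod_a\mathcal U(\mathcal H_a)$, it follows that $G$ contains all commutators of this group. Products of commutators include the special unitary group of every finite-dimensional subspace of $\mathcal H_a$. The union of these groups is dense in $\mathcal U(\mathcal H_a)$. ∎

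## 4. Collapse on a closed manifold

In this section $W$ is Morse and satisfies (H1).

### 4.1 Rescaling

In the normal chart at $o_a$, multiply functions by $(\det g)^{1/4}$, so that the measure becomes Lebesgue measure. Then $-\frac12\Delta$ becomes $\frac12\sum D_ig^{ij}D_j$ plus a smooth real function. Since $G$ does not depend on $V$, we choose a smooth $V$ cancelling this function near each minimum. On a small ball around $o_a$ we then have
$$H_0=\tfrac12|D|^2+\tfrac12D\cdot\gamma(x)D,\qquad W=W(o_a)+Q_a+w .$$
Here $\gamma=O(|x|^2)$ and $w=O(|x|^3)$, and we extend both to smooth compactly supported functions on $\mathbb R^d$.

Fix a smooth even cutoff $0\le\theta\le1$, supported in the ball and equal to $1$ near $0$. Put
$$\mathcal E_a=L^2(\mathbb R^d),\qquad J^a_\delta\phi(x)=\theta(x)\,\delta^{-d/2}\phi(x/\delta).$$

A *word* is a piecewise constant function $v:[0,L_v]\to\mathbb R$. For $\rho,h\in(0,1]$, let $U_{v,\rho,h}$ be the propagator of the control
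$$u(t)=h^{-2}\rho^{-4}\,v\big(t/(h\rho^2)\big).$$
Its duration is $h\rho^2L_v$. Set $x=\rho y$ and $t=h\rho^2s$, and remove the scalar factor $\exp(-iW(o_a)\int u)$. On the ball, (1) becomes $ih\partial_s\phi=P\phi$, where
$$P=P^0+\tfrac12\,hD\cdot\gamma(\rho y)\,hD+v(s)\rho^{-2}w(\rho y),\qquad P^0=\tfrac12|hD|^2+v(s)Q_a(y). \tag{2}$$

Let $\Phi^a_v(s)$ be the linear flow of $\dot y_j=\eta_j$, $\dot\eta_j=-v(s)\kappa_{a,j}y_j$. Put
$$\Phi_v=(\Phi^a_v(L_v))_a\in\mathbf S:=SL_2(\mathbb R)^{kd}.$$

**Lemma 3.** *Every element of $\mathbf S$ equals $\Phi_v$ for some word $v$.*

*Proof.* We follow [JS]. Let $e=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and let $f$ be its transpose. The generator of the flow is $X-vY$, with $X=(e)_{a,j}$ and $Y=(\kappa_{a,j}f)_{a,j}$. Repeated brackets with $[X,Y]$ give $(\kappa_{a,j}^ne)$ and $(\kappa_{a,j}^{n+1}f)$ for all $n\ge0$. By (H1) and the Vandermonde determinant, $X$ and $Y$ generate the Lie algebra of $\mathbf S$.

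By the accessibility theorem, the semigroup $\{\Phi_v\}$ therefore contains a nonempty open set $O$. The one-parameter groups of $X-Y$ and $X-2Y$ are relatively compact, so they lie in the closure of this semigroup. They generate $\mathbf S$, so the semigroup is dense. Hence it meets $O^{-1}\Phi$ for every $\Phi\in\mathbf S$, and so it contains $\Phi$. ∎

### 4.2 An almost conserved compact observable

Let $\operatorname{Op}_h$ denote Weyl quantization. Put $b(y,\eta)=e^{-|y|^2-|\eta|^2}$ and $A_h=\operatorname{Op}_h(b)$ for $0<h<1$. By Mehler's formula, $A_h$ is diagonal in a Hermite basis, with eigenvalues
$$(1+h)^{-d}\Big(\frac{1-h}{1+h}\Big)^{|\alpha|},\qquad \alpha\in\mathbb N^d.$$
So $A_h$ is compact and $0\le A_h\le1$. Also $A_h\to e^{-|y|^2}$ strongly as $h\to0$. Define
$$\mathcal A^a_{\rho,h}=J^a_\rho A_h(J^a_\rho)^*,\qquad 0\le\mathcal A^a_{\rho,h}\le1 .$$

By Lemma 3, fix a word $v_0$ such that $\Phi_{v_0}$ acts as $(y,\eta)\mapsto(y/2,2\eta)$ at every minimum.

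**Lemma 4.** *There is a constant $C$, independent of $\rho$ and $h$, such that $U=U_{v_0,\rho,h}$ satisfies*
$$\|U^*\mathcal A^a_{\rho/2,h}U-\mathcal A^a_{\rho,h}\|\le C\rho\qquad\text{for all }a.$$

*Proof.* Let $B(s)=\operatorname{Op}_h(b\circ\Phi^a_{v_0}(s)^{-1})$. Since $P^0$ is quadratic, $\partial_sB+\frac ih[P^0,B]=0$ exactly. The observable $J_\rho^a B(s)(J_\rho^a)^*$ equals $\mathcal A^a_{\rho,h}$ at $s=0$. At $s=L_{v_0}$ the symbol is $b(2y,\eta/2)$, so the observable equals $\mathcal A^a_{\rho/2,h}$.

Write $P=P^0+\rho R$ and $\theta_\rho=\theta(\rho y)$. Along a smooth solution of (1), the $s$-derivative of the expectation of this observable is the expectation of
$$\frac ih\Big(\rho\,\theta_\rho[R,B]\theta_\rho+[P,\theta_\rho]B\theta_\rho+\theta_\rho B[P,\theta_\rho]\Big). \tag{3}$$
This uses the equation only on the ball, because $P$ is a differential operator.

The Weyl symbol of $R$ is
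$$\tfrac12\rho^{-1}\eta\cdot\gamma(\rho y)\eta+\tfrac18h^2\rho\sum_{i,j}(\partial_i\partial_j\gamma^{ij})(\rho y)+v_0(s)\rho^{-3}w(\rho y).$$
It and each of its derivatives are $O((1+|y|+|\eta|)^3)$, uniformly in $\rho,h,s$. The symbols of $B(s)$ are bounded in the Schwartz class. The Weyl calculus and the Calderón–Vaillancourt theorem [Z, Ch. 4] give $\|[R,B]\|\le Ch$.

Next, $[P,\theta_\rho]$ is $h\rho$ times a first-order operator in $hD$ with uniformly bounded coefficients. The operators $B$ and $hD_jB$ are uniformly bounded. Hence $[P,\theta_\rho]B$ and its adjoint have norm at most $Ch\rho$.

So (3) has norm at most $C\rho$. Integrating over $[0,L_{v_0}]$ proves the lemma. ∎

### 4.3 Transport and collapse

For a diffeomorphism $F$, define the unitary operator $\mathcal L_F\psi=|\operatorname{Jac}F^{-1}|^{1/2}\,\psi\circ F^{-1}$.

**Lemma 5.** *Let $S_0$ be smooth and real, and let $F(x)=\exp_x(\sigma\nabla S_0(x))$ with $|\sigma|$ small. There is a smooth real $S_1$ such that, as $h\downarrow0$,*
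$$e^{-iS_1/h}\,e^{-ihH_0}\,e^{i\sigma S_0/h}\longrightarrow\mathcal L_F\quad\text{strongly}.$$

*Proof.* The maps $F_t=\exp(t\sigma\nabla S_0)$, $0\le t\le1$, are diffeomorphisms. By the method of characteristics, $\partial_tS+\frac12|\nabla S|^2=0$ has a smooth solution on $[0,1]$ with $S(0)=\sigma S_0$. For smooth $\psi$, the amplitude $\psi_t=\mathcal L_{F_t}\psi$ solves
$$\partial_t\psi_t+\nabla S\cdot\nabla\psi_t+\tfrac12\psi_t\Delta S=0.$$
Therefore
$$(i\partial_t-hH_0)(\psi_te^{iS/h})=-h(H_0\psi_t)e^{iS/h}=O(h).$$
Duhamel's formula and density give the claim, with $S_1=S(1)$. ∎

Take $F=\exp(-\sigma\nabla W)$ with $\sigma>0$ small. Then $W\circ F\le W-\frac\sigma2|\nabla W|^2$. Along every orbit of $F$, the gradient and the step length therefore tend to zero. Since there are finitely many critical points, the orbit converges to one of them.

At a critical point, $dF=I-\sigma\operatorname{Hess}W$ is hyperbolic. By the stable manifold theorem, a critical point that is not a local minimum attracts a null set. Hence the nonempty open basins $\Omega_a=\{x:F^n(x)\to o_a\}$ partition $M$ up to a null set. Put $\mathcal H_a=L^2(\Omega_a)$.

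**Proposition 6.** *Collapse holds.*

*Proof.* Fix $\varepsilon>0$ and finitely many unit vectors $\psi$, each in some $\mathcal H_a$. All choices below are made for these vectors simultaneously.

*Step 1: choose the scale.* Take $\rho$ with $2C\rho\le\varepsilon$ and $2L_{v_0}\rho^2\le\varepsilon$, where $C$ is the constant of Lemma 4. Let $\omega_a=\theta^2e^{-|x|^2/\rho^2}$ in the chart at $o_a$, extended by zero.

*Step 2: move the mass to the minima.* By dominated convergence,
$$\int\omega_a|\mathcal L_F^N\psi|^2=\int(\omega_a\circ F^N)|\psi|^2\longrightarrow1\qquad(N\to\infty).$$
Fix a large $N$. Apply Lemma 5 with $S_0=-W$ successively $N$ times, using $e^{icW}\in G$. This gives propagators of arbitrarily small duration that send each $\psi$ arbitrarily close to a function with the same modulus as $\mathcal L_F^N\psi$. So some propagator $U^0$ of duration at most $\varepsilon$ satisfies $\int\omega_a|U^0\psi|^2>1-\varepsilon$.

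*Step 3: choose $h$.* Since $\mathcal A^a_{\rho,h}\to\omega_a$ strongly, we can fix $h$ with
$$\langle\mathcal A^a_{\rho,h}U^0\psi,U^0\psi\rangle>1-\varepsilon.$$

*Step 4: contract.* Let $\delta_n=2^{-n}\rho$ and
$$U_n=U_{v_0,\delta_{n-1},h}\cdots U_{v_0,\delta_0,h}\,U^0.$$
Its duration is at most $2\varepsilon$. Summing the errors in Lemma 4 gives $\langle\mathcal A^a_{\delta_n,h}U_n\psi,U_n\psi\rangle>1-2\varepsilon$. Since $0\le\mathcal A^a_{\delta_n,h}\le1$, it follows that
$$\|U_n\psi-J^a_{\delta_n}\phi_n\|\le\sqrt{2\varepsilon},\qquad \phi_n:=A_h(J^a_{\delta_n})^*U_n\psi .$$
The operator $A_h$ is compact and independent of $n$. Hence $\phi_n$ converges along a subsequence to a profile $\phi$. As $\varepsilon$ was arbitrary, collapse holds. ∎

## 5. Control at small scales

We treat two cases together. In Theorem A, put $m=3$ and $W_a=C_a$. In Theorem B there is one minimum, with $\kappa=1$ and $\gamma=0$; put $m=4$ and $W_1=-y^4/24$.

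Write $\operatorname{Op}=\operatorname{Op}_1$. Let $M^a_v(s)$ be the evolution operator of $\frac12|D|^2+v(s)Q_a$ on $L^2(\mathbb R^d)$. It preserves bounded subsets of the Schwartz class, uniformly in $s\in[0,L_v]$, and
$$M^a_v(s)^*\operatorname{Op}(r)M^a_v(s)=\operatorname{Op}(r\circ\Phi^a_v(s)).$$
In particular, $\Phi^a_v(s)$ determines $M^a_v(s)$ up to a scalar. Define homogeneous polynomials of degree $m$ in $(y,\eta)$ by
$$q^a_v(s)=\int_0^sv(s')\,W_a\circ\Phi^a_v(s')\,ds',\qquad q_v=(q^a_v(L_v))_a .$$

**Lemma 7.** *Fix a word $v$. With $z_a=\exp(-iW(o_a)\int u)$, we have*
$$U_{v,\delta,1}J^a_\delta\phi=z_aJ^a_\delta M^a_v(L_v)\big(\phi-i\delta^{m-2}\operatorname{Op}(q^a_v(L_v))\phi\big)+O(\delta^{m-1})$$
*in $L^2$, uniformly for $\phi$ in bounded subsets of the Schwartz class.*

*Proof.* Take $h=1$ and $\rho=\delta$ in (2). By Taylor's formula,
$$P=P^0+\delta^{m-2}vW_a+O(\delta^{m-1})$$
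on bounded sets of Schwartz functions. On these sets, the commutator with the cutoff is $O(\delta^\infty)$.

The function $\phi(s)=M^a_v(s)\big(1-i\delta^{m-2}\operatorname{Op}(q^a_v(s))\big)\phi$ satisfies
$$i\partial_s\phi(s)=(P^0+\delta^{m-2}vW_a)\phi(s)+O(\delta^{2m-4}).$$
Since $2m-4\ge m-1$, Duhamel's formula applied to $J^a_\delta\phi(s)$ gives the claim. ∎

Let $\mathcal K_a$ be the closed semigroup of those $Z$ for which $(1,\dots,Z,\dots,1)\in\mathcal K$, with $Z$ in position $a$. The propagator in Lemma 7 has duration $\delta^2L_v$. So Lemmas 3 and 7 give
$$e^{itD_j^2},\ e^{ity_j^2}\in\mathcal K_a\qquad\text{for all }a,\ j,\ t\in\mathbb R. \tag{4}$$

### 5.1 Accumulating the anharmonic term

Call $v$ a *loop* if $\Phi_v=I$. Put $\ell_v=0$ if $m=3$, and $\ell_v=L_v$ if $m=4$. Let $\mathcal C$ be the closure of
$$\{c\,(\ell_v,q_v):c>0,\ v\text{ a loop}\}.$$
If $v*v'$ denotes $v$ followed by $v'$, then
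$$\Phi_{v*v'}=\Phi_{v'}\Phi_v,\qquad q_{v*v'}=q_v+q_{v'}\circ\Phi_v. \tag{5}$$
Thus $\mathcal C$ is a closed convex cone.

It is invariant under $(\ell,q)\mapsto(\ell,q\circ\Phi)$ for all $\Phi\in\mathbf S$. Indeed, choose words $v_\pm$ with $\Phi_{v_\pm}=\Phi^{\pm1}$. For a loop $v$, the loop $v_+*v^{*n}*v_-$ has data $n(\ell_v,q_v\circ\Phi)+O(1)$. Divide by $n$ and let $n\to\infty$.

**Lemma 8.** *If $(0,f)\in\mathcal C$ and each component $f_a$ depends only on $y$, then $(e^{-if_a})_a\in\mathcal K$.*

*Proof.* Let $\phi$ be Schwartz. The functions $\phi_t=e^{-itf_a}\phi$, $0\le t\le1$, are bounded in the Schwartz class. Fix a loop $v$ and $c>0$, and put $\tau=\delta^{m-2}/c$. Since $M^a_v(L_v)$ is a scalar, Lemma 7 gives a unimodular $z_a'$, independent of $\phi$ and $t$, with
$$\|U_{v,\delta,1}J^a_\delta\phi_t-z_a'J^a_\delta\phi_{t+\tau}\|\le\tau\,\|\operatorname{Op}(cq^a_v(L_v)-f_a)\phi_t\|+O(\delta^{m-1}).$$

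Repeat the loop $\lfloor1/\tau\rfloor$ times. Up to a phase, this sends $J^a_\delta\phi$ to $J^a_\delta e^{-if_a}\phi$ with error at most
$$\sup_t\|\operatorname{Op}(cq^a_v(L_v)-f_a)\phi_t\|+O(\delta).$$
The duration is at most $cL_v\delta^{4-m}$, which tends to $c\ell_v$ as $\delta\to0$. First choose $c(\ell_v,q_v)$ close to $(0,f)$, and then take $\delta$ small. ∎

Let $\mathcal F_a$ be the set of real measurable $f$ on $\mathbb R^d$ with $e^{itf}\in\mathcal K_a$ for all real $t$. It is a vector space containing the constants, and it is closed under almost-everywhere limits.

If $f\in\mathcal F_a$ is a polynomial, then by (F1),
$$e^{-if/\tau}e^{it\tau^2D_j^2}e^{if/\tau}=e^{it(\tau D_j+\partial_jf)^2}\longrightarrow e^{it(\partial_jf)^2}\qquad(\tau\to0).$$
This is the limit used in [DN], but by (4) both signs of $t$ are now available. By polarization,
$$f,f'\in\mathcal F_a\text{ polynomials}\quad\Longrightarrow\quad\Gamma_j(f,f'):=\partial_jf\,\partial_jf'\in\mathcal F_a. \tag{6}$$

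### 5.2 The cubic case

**Lemma 9.** *If $m=3$, every monomial of $C_a$ belongs to $\mathcal F_a$.*

*Proof.* We drop the coordinate $\ell=0$. The element $-I\in\mathbf S$ acts on cubics by $-1$, so $\mathcal C$ is an invariant linear subspace.

The space of $k$-tuples of cubics is the direct sum of spaces $\mathcal P_{a,\alpha}$ with $|\alpha|=3$. Here $\mathcal P_{a,\alpha}$ consists of the polynomials in position $a$ that are homogeneous of degree $\alpha_j$ in $(y_j,\eta_j)$ for each $j$. These representations $\bigotimes_j\operatorname{Sym}^{\alpha_j}\mathbb R^2$ of $\mathbf S$ are irreducible and pairwise inequivalent. Hence $\mathcal C$ contains every $\mathcal P_{a,\alpha}$ onto which it projects nontrivially.

By Lemma 8, it therefore suffices to show, for each $a$ and $\alpha$, that
$$b_v:=\int_0^{L_v}v(s)\,y^\alpha\circ\Phi^a_v(s)\,ds$$
is nonzero for some loop.

Suppose it vanishes on all loops. The polynomials $b_v$ obey the rule (5). By Lemma 3, two words with the same $\Phi_v$ can be completed to loops by a common word. So $b_v$ depends only on $\Phi_v$.

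Choose $v_1$ with $\Phi_{v_1}=-I$. Comparing $v*v_1$ with $v_1*v$ gives
$$b_v+b_{v_1}\circ\Phi_v=b_{v_1}-b_v.$$
Thus $b_v=\beta\circ\Phi_v-\beta$ for every word $v$, where $\beta=-b_{v_1}/2$. Take $v$ constant and differentiate at $L_v=0$. Since the constant is arbitrary,
$$\eta\cdot\partial_y\beta=0,\qquad-\sum_j\kappa_{a,j}\,y_j\,\partial_{\eta_j}\beta=y^\alpha .$$

Let $\xi(y)\cdot\eta$ be the part of $\beta$ that is linear in $\eta$. The first equation gives $\partial_i\xi_j+\partial_j\xi_i=0$, so $\xi$ is affine. But $\xi$ is homogeneous of degree two, so $\xi=0$. At $\eta=0$, the second equation now reads $0=y^\alpha$, a contradiction. ∎

**Proposition 10.** *Under (H1) and (H2), $\mathcal K=\prod_a\mathcal U(L^2(\mathbb R^d))$.*

*Proof.* Fix $a$. By (H2), each variable $y_j$ occurs in a monomial $y_jy_ly_r$ of $C_a$, where indices may coincide. Lemma 9 and (6) give $\nu=y_j^2y_l^2\in\mathcal F_a$.

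On monomials divisible by $\nu$, the maps $\Gamma_l(\nu,\cdot)$ and $\Gamma_j(\nu,\cdot)$ multiply by $y_j^2$ and $y_l^2$ respectively, up to nonzero constants. So $\nu\,\mathbb R[y_j^2,y_l^2]\subset\mathcal F_a$. Locally uniform approximation on $\{\nu\ne0\}$ gives $y_j^4\in\mathcal F_a$.

Suppose two monomials $\mu,\mu'\in\mathcal F_a$ share a variable $y_j$. Then $\mu\mu'\in\mathcal F_a$, because it is a nonzero multiple of $\Gamma_j(\Gamma_j(y_j^4,\mu),\mu')$. By the second part of (H2), the product $\mu_0$ of all monomials of $C_a$ lies in $\mathcal F_a$. It involves every variable. Hence $\mu_0\mathcal B\subset\mathcal F_a$, where $\mathcal B$ is the unital algebra generated by the $y_j^2$ and the monomials of $C_a$.

By the first part of (H2), $\mathcal B$ separates the points of $(\mathbb R\setminus\{0\})^d$. Apply Stone–Weierstrass on an exhaustion of this set by compact sets. It shows that every continuous real function is an almost-everywhere limit of elements of $\mu_0\mathcal B$, and so lies in $\mathcal F_a$. Now (4) and Lemma 1 give $\mathcal K_a=\mathcal U(L^2(\mathbb R^d))$. ∎

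## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Call an open set $E$ *good* if $G$ contains $\mathcal U(L^2(E))$, extended by the identity. By Propositions 2, 6 and 10, each basin $\Omega_a$ is good. It remains to connect the basins.

Open subsets of good sets are good. Also, if two good sets $E,E'$ intersect, then $E\cup E'$ is good. To see this, let $X\subset L^2(E)$ and $X'\subset L^2(E'\setminus E)$ be finite-dimensional. Some element of $\mathcal U(L^2(E))$ maps $X$ into $L^2(E\cap E')$. It conjugates $\mathcal U(X\oplus X')$ into $\mathcal U(L^2(E'))$. So $\mathcal U(X\oplus X')\subset G$, and the union of these groups is dense in $\mathcal U(L^2(E\cup E'))$.

Multiplication by a unimodular function preserves each $\mathcal H_a$, so it lies in $G$. Lemma 5 now gives $\mathcal L_{F_\sigma}\in G$ for $F_\sigma=\exp(\sigma\nabla S)$, for any smooth real $S$ and small $|\sigma|$. Also $\mathcal L_{F_\sigma}^{-1}=\mathcal L_{F_\sigma}^\top\in G$. Hence $F_\sigma$ maps good sets to good sets.

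Let $E$ be a maximal good union of basins, and suppose it omits a basin. Since $M$ is connected, $1_E$ has nonzero distributional gradient. The fields $\varphi\nabla S$ with $\varphi\ge0$ span all smooth vector fields. So for some such $\varphi$ and $S$,
$$\frac d{d\sigma}\Big|_{\sigma=0}\int_{F_\sigma(E)}\varphi=\int_E\operatorname{div}(\varphi\nabla S)\neq0 .$$
For small $\sigma$ of the appropriate sign, $F_\sigma(E)\setminus E$ has positive measure. Thus $F_\sigma(E)$ meets an omitted basin $\Omega_b$, and it also meets $E$. Then $E\cup\Omega_b$ is good, contradicting maximality.

So $E$ has full measure, and $G=\mathcal U(L^2(M))$. ∎

**Proof of Theorem B.** We may take $V=0$. Then every element of $G$ commutes with the reflection, which is also the reflection about the minimum $x=\pi$.

The word $v\equiv1$ on $[0,2\pi]$ is a loop, with $q_v=-\frac\pi{32}(y^2+\eta^2)^2$. Compose with $(y,\eta)\mapsto(\lambda y,\eta/\lambda)$, multiply by $\lambda^{-4}$, and let $\lambda\to\infty$. This shows that $(0,-y^4)\in\mathcal C$. By Lemma 8, $e^{ity^4}\in\mathcal K$ for $t\ge0$.

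By (4) and (F2), $e^{it(D^2+y^4)}\in\mathcal K$ for $t\ge0$. The operator $D^2+y^4$ has compact resolvent, so (F3) extends this to all real $t$. Applying (F2) to $t(D^2+y^4)$ and $-tD^2$ gives $y^4\in\mathcal F_1$.

By (4) and (6), $\mathcal F_1$ contains all even polynomials, and hence every $\cos\xi y$. By Lemma 1, $\mathcal K$ contains all unitaries commuting with parity.

Finally, split $L^2(M)$ and $L^2(\mathbb R)$ into their even and odd parts. The propagators and $J_\delta$ respect parity. So collapse, given by Proposition 6, holds for these two blocks: project each profile onto the appropriate parity. Proposition 2, applied to the two blocks, finishes the proof. ∎

## 7. Proof of Theorem C

Take $V=0$. We apply Proposition 2 with one block and $\mathcal E=L^2(0,\infty)$. Let $J_\delta\phi$ be the restriction of $\delta^{-1/2}\phi(x/\delta)$ to $(0,1)$.

Let $P_v=\frac12D^2+vy$ on $(0,\infty)$, with a Dirichlet condition at $0$. For $v>0$ it has an orthonormal eigenbasis
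$$c_\alpha\operatorname{Ai}(\mu y-\alpha),\qquad\mu=(2v)^{1/3},\quad\operatorname{Ai}(-\alpha)=0.$$
The eigenvalues are $v\alpha/\mu$, and $|c_\alpha|\le C\mu^{1/2}$.

### The semigroup $\mathcal K$ is the whole unitary group

Apply the control $u=v\delta^{-3}$ for time $s\delta^2$. Each rescaled eigenfunction of $P_v$, cut off near $x=1$, solves the eigenvalue equation on $(0,1)$ up to $O(\delta^\infty)$. Hence $e^{-isP_v}\in\mathcal K$ for $s\ge0$, and by (F3) for all real $s$. Letting $v\to0$, or $v\to\infty$ with $s=t/v$, we obtain from (F1)
$$e^{itP_0},\ e^{ity}\in\mathcal K\qquad(t\in\mathbb R).$$

Fix $r>0$ and put $R_c=e^{-i(r/c)P_0}e^{-icy}$. Both $R_c$ and $R_c^{-1}$ lie in $\mathcal K$. Extend $\phi\in\mathcal E$ by zero to $\mathbb R$. The method of images and Galilean invariance give, as $c\to\infty$,
$$R_c\phi=e^{-irc/2}\big(e^{-icy}\phi(r+y)-e^{icy}\phi(r-y)\big)+o(1)\quad\text{in }L^2(0,\infty).$$
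Applying this to $\phi$ and to $e^{it|y-r|}\phi$ shows that $R_c^{-1}e^{ity}R_c\to e^{it|y-r|}$ strongly.

Linear combinations of the functions $|y-r|$ include all hat functions. By pointwise approximation, $e^{if}\in\mathcal K$ for every continuous real $f$.

Identify $\mathcal E$ with the odd functions on $\mathbb R$. Apply Lemma 1 to the semigroup of unitaries of $L^2(\mathbb R)$ that commute with parity and whose odd part lies in $\mathcal K$. This gives $\mathcal K=\mathcal U(\mathcal E)$.

### Collapse holds

It suffices to treat finitely many unit vectors $\psi$ supported in $(0,r_0)$, with $r_0<1$. Fix $r_0<r_1<r_2<1$ and a small $T>0$. Let $X_v$ be the finite-dimensional spectral subspace of $P_v$ for $[0,r_1v]$. Let $\phi_v$ be the projection of $e^{iy^2/(2T)}\psi$ onto $X_v$. By (F1) applied to $P_v/v\to y$,
$$\phi_v\longrightarrow e^{iy^2/(2T)}\psi\qquad(v\to\infty).$$

We use the classical lens transform. Put $\rho=1-t/T$ and
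$$\Psi(t,x)=\rho^{-1/2}e^{-ix^2/(2T\rho)}\big(e^{-i(t/\rho)P_v}\phi_v\big)(x/\rho),\qquad0\le t<T.$$
Direct differentiation shows that $\Psi$ solves (1) on the half-line with $u(t)=v\rho^{-3}$, and that $\Psi(t,0)=0$.

We have $\dim X_v=O(\mu^{3/2})$, and $\alpha\le r_1\mu$ for the eigenfunctions in $X_v$. By the decay of $\operatorname{Ai}$ and $\operatorname{Ai}'$, every $\phi$ in the unit ball of $X_v$ satisfies
$$|\phi(y)|+|\phi'(y)|\le C\mu^3e^{-\mu(y-r_1)}\qquad(y\ge r_2,\ v\ge1).$$
Therefore, for $r_2\le x\le1$,
$$|\Psi|+|\partial_x\Psi|\le C_T\,\mu^3\rho^{-3/2}e^{-\mu(r_2-r_1)/\rho}.$$
This tends to zero as $v\to\infty$, uniformly in $t<T$.

Cut $\Psi$ off between $r_2$ and $1$ and apply Duhamel's formula. For a fixed large $v$, the solution in the box starting from $\psi$ stays, for all $t<T$, within $\varepsilon$ of
$$\Psi(t)|_{(0,1)}=J_\rho\big(e^{-i\rho y^2/(2T)}e^{-i(t/\rho)P_v}\phi_v\big).$$
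Since $X_v$ is finite-dimensional, the expression in parentheses converges along a sequence $t_n\uparrow T$, for all the given $\psi$ at once.

Finally, approximate $u$ in $L^1(0,t_n)$ by piecewise constant controls. This approximates the evolution operator in norm, because $W$ is bounded. So collapse holds, and Proposition 2 proves Theorem C. ∎

## 8. Proof of Theorem D

We make the force in the $x$ direction one-signed. This obstructs classical control. It does not obstruct quantum control, because phases only matter modulo $2\pi$.

Let $\mathcal N$ be the set of smooth $f\ge0$ on $\mathbb R^2$ with $\partial_xf\le0$. By separability, choose $f_n\in\mathcal N$ such that every $f\in\mathcal N$ is a locally uniform limit of a subsequence. Let $\chi\in C_c^\infty(-2,2)$ be nonnegative and equal to $1$ on $[-1,1]$. Define
$$V(x,y)=\sum_{n\ge1}n\,\chi\Big(\frac{y-10^n}n\Big)f_n(x,y-10^n).$$
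The summands have disjoint, locally finite supports, so $V\in\mathcal N$. Each $H_0+uy$ is essentially self-adjoint on $C_c^\infty$ by the Faris–Lavine theorem [RS, §X.5].

**The classical system.** For every control, $\dot p_x=-\partial_xV\ge0$. So no reachable set is dense, and $T_c=+\infty$.

**The quantum system.** We have $e^{icy}\in G$ for all real $c$, and
$$e^{-icy/\tau}e^{-i\tau H_0}e^{icy/\tau}=e^{-ic^2/(2\tau)}e^{-i(\tau H_0+cD_y)}.$$
Take $\tau=c^2/(4\pi n)$ and let $n\to\infty$. By (F1), $G$ contains all translations in $y$.

Conjugating $e^{-iH_0/n}$ by the translation by $10^n$ shows that
$$\exp\Big(-i\Big(-\frac{\Delta}{2n}+\frac1nV(x,y+10^n)\Big)\Big)\in\mathcal R_{2/n}.$$
The potential here equals $f_n$ on $\{|y|\le n\}$. By (F1), $e^{-if}\in G$ for every $f\in\mathcal N$.

Now let $\varphi\in C_c^\infty(\mathbb R^2)$ be real. Choose a grid $x_0<\dots<x_l$ with $\operatorname{supp}\varphi\subset(x_0,x_l)\times\mathbb R$, and an integer $K>\sup|\varphi|$. Put
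$$f(x,y)=\sum_{j<l}\varphi(x_j,y)1_{[x_j,x_{j+1})}(x)+2\pi K\,\#\{j:x_j>x\}.$$
This function is nonnegative and nonincreasing in $x$. Its mollifications in $x$ lie in $\mathcal N$, so $e^{-if}\in G$. As the mesh tends to zero, $e^{-if}\to e^{-i\varphi}$. By pointwise approximation, $e^{-i\varphi}\in G$ for every smooth real $\varphi$.

Let $\varphi$ be a real combination of $x$, $y$ and $e^{-(x^2+y^2)/2}$. By (F2), $e^{-it(H_0+\varphi)}\in\mathcal R_{2t}$ for every $t>0$. So our system approximates, in at most twice the time, every propagator of the system with these three control potentials.

Beauchard and Pozzoli [BP2, Theorem 4] prove that this three-control system steers any unit vector arbitrarily close to any other, up to a constant phase, in arbitrarily small time. Their hypothesis is that $V\in L^2_{\rm loc}$ and $V\ge-C(1+x^2+y^2)$, which holds here. The factor $\frac12$ in front of $\Delta$ is removed by rescaling time. Constant phases belong to $G$, so $T_q=0$. ∎
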